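\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}

\newcommand{\lc}{\lambda_\mathrm{c}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\nto}{\nrightarrow}

\title{An explicit superdiffusive bound for the critical contact process
in $1+1$ space-time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nearest-neighbor contact process on $\Z$ with infection rate
$\lambda$. Let $\theta$ be the survival probability, $\alpha$ the edge speed,
and $m$ the exponential decay rate of the probability that a long interval is
healthy in the upper invariant measure. We prove that
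$\lambda\theta m^2\le2\alpha^3$ throughout the supercritical phase. We deduce
that the critical process on $n$ sites dies out within a time of order
$n^{11/6}$, and that the critical right edge is displaced by at least a
constant times $t^{6/11}$ with probability bounded away from zero. The dynamic
exponent, whose predicted value is $1.58\ldots$, is therefore at most $11/6$.
The main inputs are a comparison between gaps in the invariant measure and the
gap behind the edge, and an elementary inequality for four positive numbers.
\end{abstract}

\section{Introduction and the main results}
The contact process of Harris \cite{h74} describes an infection that passes
between neighbors and confers no immunity. Its one-dimensional version is a
standard representative of the directed-percolation universality class. The
critical exponents of this class are known numerically to many digits, but none
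has been determined rigorously. This paper concerns the dynamic exponent, which
relates the scales of time and space at the critical point.

We use the graphical representation on $\Z\times\mathbb R$. Every site carries
recovery marks at rate 1 and sends arrows to each of its two neighbors at rate
$\lambda$, according to independent Poisson processes. An infection path is a
right-continuous $\Z$-valued function of time that jumps only along arrows and
avoids the recovery marks. For $A\subset\Z$, let $\xi_t^A$ be the set of sites
reached at time $t$ by infection paths from $A\times\{0\}$. As
$t\uparrow\infty$, the law of $\xi_t^\Z$ decreases to the upper invariant
measure. We write $\eta$ for a random set with this limiting law.

Three quantities describe the supercritical phase. The first is the survival
probability, which also defines the critical point:
\begin{align}
\theta=\mP\big(\xi_t^{\{0\}}\ne\varnothing\text{ for all }t\big),&&
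\lc=\inf\{\lambda:\theta>0\}.
\end{align}
It is known that $1<\lc\le2$ \cite[Chapter VI]{l85} and that $\theta=0$ at
$\lc$ \cite{bg90}. The second is the speed of the right edge
$r_t=\max\xi_t^{(-\infty,0]}$. For $\lambda>\lc$,
\begin{align}\label{eq:speed}
\alpha=\lim_{t\uparrow\infty}\frac{\mE r_t}t
 =\lim_{t\uparrow\infty}\frac{r_t}t\in(0,\infty)\qquad\text{a.s.}
\end{align}
(see \cite{d80} or \cite[Chapter VI]{l85}). The third is the inverse
correlation length
\begin{align}
m=\liminf_{k\uparrow\infty}\frac{-\log e_k}k,&&
e_k=\mP\big(\eta\cap[1,k]=\varnothing\big),
\end{align}
which is positive and finite for $\lambda>\lc$ \cite{dg83}.

Besides monotonicity and the FKG inequality, we use two basic properties. One is
planarity: two infection paths cannot exchange their order without meeting. The
other is self-duality, which comes from reversing time:
\begin{align}\label{eq:dual}
\mP(\xi_t^A\cap B=\varnothing)=\mP(\xi_t^B\cap A=\varnothing).
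\end{align}
In particular, $\mP(0\in\eta)=\theta$, and $e_k$ is the probability that
$\xi^{[1,k]}$ dies out.

Let $\sigma_n$ be the extinction time of the process restricted to
$\{1,\dots,n\}$, with all $n$ sites initially infected. It is logarithmic in $n$
below $\lc$ and exponential in $n$ above $\lc$ \cite{dl88,ds88}. At $\lc$, one
expects a dynamic exponent $z$ such that
\begin{align}
\mE\sigma_n=n^{z+o(1)},&&\mE|r_t|=t^{1/z+o(1)}.
\end{align}
A diffusive edge would give $z=2$, whereas series expansions predict a
substantially smaller value. Table~\ref{tab} lists the upper bounds on $z$.

\begin{table}[ht]
\begin{center}
\caption{\label{tab}Upper bounds on the dynamic exponent, and its predicted value.}
\medskip
{\renewcommand\arraystretch{1.25}
\begin{tabular}{|l|l|c|}
\hline
Reference & Model & $z$\\
\hline
Durrett, Schonmann, Tanaka \cite{dst89} & contact process & $\le4$\\
Duminil-Copin, Tassion, Teixeira \cite{dctt18} & oriented percolation & $\le5/2$\\
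Spece \cite{sp26} & oriented percolation & $<2$\\
Theorem~\ref{thm:main} & contact process & $\le11/6$\\
\hline
Jensen \cite{j99} (numerical) & oriented percolation & $1.580745$\\
\hline
\end{tabular}}
\end{center}
\end{table}

Our results are as follows. They do not assume that any exponent exists.

\begin{thm}\label{thm:main}
\begin{enumerate}[(i)]
\item
For every $\lambda>\lc$,
\begin{align}\label{eq:main1}
\lambda\,\theta\,m^2\le2\alpha^3.
\end{align}
\item
Let $\lambda=\lc$. There is a $c>0$ such that, for all $n\in\N$ and $t>0$,
\begin{align}\label{eq:main2}
\mP(\sigma_n>t)\le2\exp\big(-ct/n^{11/6}\big).
\end{align}
In particular, $\mE\sigma_n\le(2/c)\,n^{11/6}$.
\item
Let $\lambda=\lc$. There is a $c'>0$ such that, for all sufficiently large $t$,
\begin{align}\label{eq:main3}
\mP\big(|r_t|\ge c't^{6/11}\big)\ge\frac1{28}.
\end{align}
\end{enumerate}
\end{thm}

\paragraph{Remark:}
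\begin{enumerate}
\item
The study of $\sigma_n$ at the critical point goes back to \cite{dst89}, where
it is shown that $\sigma_n/n\to\infty$ and $\sigma_n/n^4\to0$ in probability.
For critical oriented percolation, \cite{dctt18} establishes the box-crossing
property and places the width of a cluster of height $t$ between $ct^{2/5}$ and
$t^{1-\vep}$; the authors state that these results extend to the contact
process. The closest earlier result is the recent preprint of Spece
\cite[Theorem 5]{sp26}. It shows that the variance of the right edge of critical
oriented percolation is at least $ct^{1+\vep}$, for an unspecified $\vep>0$ that
depends on the box-crossing constants. To our knowledge,
Theorem~\ref{thm:main} gives the first explicit superdiffusive exponent for
either model. Constants from crossing estimates enter our bounds only as
prefactors.

\item
The number $11/6$ has a simple explanation. Scaling theory predicts that
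$\theta$, $m$ and $\alpha$ vanish as powers of $\lambda-\lc$, with exponents
$\beta$, $\nu_\perp$ and $(z-1)\nu_\perp$. Then \eqref{eq:main1} becomes
\begin{align}\label{eq:exponents}
z\le\frac53+\frac\beta{3\nu_\perp},
\end{align}
and hyperscaling supplies $2\beta\le\nu_\perp$. In the proof, the latter is
replaced by the finite-size estimate \eqref{eq:block} below. We obtain it by
gluing box crossings, as in \cite{dctt18}, and by splitting a path into a
forward and a time-reversed part, as in Sakai's work on hyperscaling
\cite{s02,s18}.

\item
The proof of \eqref{eq:main1} starts from the stationarity equation for healthy
intervals. Holley and Liggett \cite{hl78} solved this equation within the class
of renewal measures in order to prove $\lc\le2$. We apply it to the true
invariant measure, where it does not close, and replace independence of adjacent
gaps by a one-sided comparison (Lemma~\ref{lmm:gap}). That comparison relies on
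the following theorem of van den Berg, H\"aggstr\"om and Kahn, the directed form
of \cite[Theorem 1.5]{bhk1}.

\begin{thm}[Theorem 3 in \cite{bhk2}]\label{thm:bhk}
Consider independent bond percolation on a finite directed graph, and let $S,T$
be disjoint sets of vertices. Let $C^+(S)$ be the set of edges on open paths
that begin in $S$, and $C^-(T)$ the set of edges on open paths that end in $T$.
Conditionally on $S\nto T$, any two functions that are both decreasing in
$C^+(S)$ and increasing in $C^-(T)$ are positively correlated.
\end{thm}

We also use the alternate resampling of leftmost and rightmost paths from
\cite[Section 3.1]{bhk2}. Related orderings of extreme paths are due to Andjel
and Gray \cite{ag16}.

\item
Theorem~\ref{thm:main} does not identify $z$. Even with the numerical value
$\beta/\nu_\perp=0.252\ldots$ from \cite{j99}, the right-hand side of
\eqref{eq:exponents} is about $1.75$. Our proof also uses continuous time, in
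which gaps merge only two at a time. It does not cover oriented percolation as
it stands.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}
For $j,k\in\N=\{1,2,\dots\}$ and $t>0$, define
\begin{align}
u_k(t)&=\mP\big(\xi_t^\Z\cap[0,k)=\{0\}\big),\\
g_{j,k}(t)&=\mP\big(\xi_t^\Z\cap(-j,k)=\{0\}\big),\\
f_j(t)&=\mP\big(\xi_t^{(-\infty,0]}\cap(r_t-j,r_t)=\varnothing\big).
\end{align}
Thus $f_j(t)$ is the probability that the edge is at distance at least $j$ from
the next infected site. Let $u_k$ and $g_{j,k}$ be the limits of $u_k(t)$ and
$g_{j,k}(t)$ as $t\uparrow\infty$, that is, the corresponding probabilities for
$\eta$. We first derive the theorem from two lemmas, whose proofs come last.

\begin{lmm}\label{lmm:gap}
For all $\lambda>0$, $t>0$ and $j,k\in\N$,
\begin{align}\label{eq:gap}
g_{j,k}(t)\ge f_j(t)\,u_k(t).
\end{align}
\end{lmm}

\begin{lmm}\label{lmm:four}
Let $X,X'$ be i.i.d.\ $\N$-valued random variables with finite mean. There is a
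function $\Omega:\N\to[\frac12,(\mE X)^2]$ such that, for every
$h:\N\to[0,\infty)$,
\begin{align}\label{eq:four}
\mE\big[\Omega(X+X')\max\{h(X),h(X')\}\big]\ge2\,\mE\big[\Omega(X)h(X)\big].
\end{align}
\end{lmm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) assuming
Lemmas~\ref{lmm:gap}--\ref{lmm:four}]
With $e_0=1$, translation and reflection invariance give
\begin{align}
u_k=e_{k-1}-e_k,&&u_1=\theta,&&\sum_ku_k\le1,&&g_{j,k}=g_{k,j}.
\end{align}
An interval of $n-1$ sites becomes healthy when its only infected site recovers.
It ceases to be healthy when an infection enters through one of its two ends. In
the invariant measure these rates balance:
\begin{align}\label{eq:balance}
\sum_{j+k=n}g_{j,k}=2\lambda u_n\qquad(n\ge2).
\end{align}

Next we remove the time dependence from \eqref{eq:gap}. The edge advances by one
at rate $\lambda$ and retreats to the next infected site at rate 1. Hence
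\begin{align}\label{eq:drift}
\mE r_T=\lambda T-\int_0^T\sum_jf_j(t)\,dt.
\end{align}
Since $\xi_t^\Z$ dominates $\eta$, the case $k=1$ of \eqref{eq:gap} yields
$f_j(t)\le e_{j-1}/\theta$. This bound is summable because $m>0$. Choose a
sequence $T\uparrow\infty$ along which $T^{-1}\int_0^Tf_j(t)\,dt$ has a limit
$f_j$ for every $j$. By \eqref{eq:speed}, \eqref{eq:gap}, \eqref{eq:drift} and
dominated convergence,
\begin{align}\label{eq:f}
F:=\sum_jf_j=\lambda-\alpha,&&g_{j,k}\ge f_ju_k.
\end{align}
We have $F\ge f_1=1$. Moreover, each $f_j$ is positive. Indeed, the event
defining $f_j(t)$ occurs if, during $[t-1,t]$, no arrow leaves
$[r_{t-1}-j,r_{t-1}]$, the site $r_{t-1}$ has no recovery mark, and every site
of $(r_{t-1}-j,r_{t-1})$ has one.

Now we bound the first moment of $f$. For $0<s<m$, the sum $\sum_kku_ke^{sk}$ is
positive and finite. By \eqref{eq:balance}, the symmetry of $g$ and
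\eqref{eq:f},
\begin{align}
\lambda\sum_{n\ge2}nu_ne^{sn}=\sum_{j,k}k\,g_{j,k}\,e^{s(j+k)}
 \ge\sum_jf_je^{sj}\sum_kku_ke^{sk}.
\end{align}
Therefore $\lambda\ge\sum_jf_je^{sj}\ge F+s\sum_jjf_j$. Let $X$ have the law
$\mP(X=j)=f_j/F$. Letting $s\uparrow m$, we find
\begin{align}\label{eq:mean}
\mE X\le\sum_jjf_j\le\frac\alpha m.
\end{align}

Finally, let $h(k)=u_k/f_k$. The inequality in \eqref{eq:f} and the symmetry of
$g$ give $g_{j,k}\ge f_jf_k\max\{h(j),h(k)\}$. We sum \eqref{eq:balance} against
the function $\Omega$ of Lemma~\ref{lmm:four}:
\begin{align}
2\lambda\sum_{n\ge2}u_n\Omega(n)
&\ge F^2\,\mE\big[\Omega(X+X')\max\{h(X),h(X')\}\big]\nonumber\\
&\ge2F^2\,\mE\big[\Omega(X)h(X)\big]=2F\sum_{k\ge1}u_k\Omega(k).
\end{align}
These sums are finite, so we may rearrange and use \eqref{eq:f}--\eqref{eq:mean}
to obtain
\begin{align}
\frac{\lambda\theta}2\le\lambda u_1\Omega(1)
 \le(\lambda-F)\sum_{k\ge1}u_k\Omega(k)\le\alpha\,(\mE X)^2\le\frac{\alpha^3}{m^2}.
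\end{align}
This is \eqref{eq:main1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $V_\lambda(w,t)$ and $H_\lambda(w,t)$ be the probabilities that an infection
path inside $[0,w]\times[0,t]$ crosses this box from bottom to top and from left
to right, respectively. We claim that there is an absolute constant
$\vep\in(0,\frac12)$ such that, for all $\lambda,n,t$, the condition
\begin{align}\label{eq:cond}
V_\lambda(n,2t)\ge1-\vep,&&H_\lambda(3n,t)\ge1-\vep
\end{align}
implies
\begin{align}\label{eq:block}
m\ge\frac{\log2}n,&&(n+1)\,\theta^2\ge\frac12.
\end{align}

To see this, consider the sites $(i,j)\in\Z^2$ with $i+j$ even, with bonds
oriented from $(i,j)$ to $(i\pm1,j+1)$. Call $(i,j)$ good if both of the
following occur:
\begin{itemize}
\item
$[in,(i+1)n]\times[jt,(j+2)t]$ is crossed from bottom to top,
\item
$[(i-1)n,(i+2)n]\times[(j+1)t,(j+2)t]$ is crossed from left to right and from
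right to left.
\end{itemize}
Under \eqref{eq:cond}, each site is good with probability at least $1-3\vep$,
independently of the sites at $\ell^\infty$-distance greater than 3. For small
$\vep$, the good sites dominate an i.i.d.\ site percolation of density as close
to 1 as we wish \cite{lss97}. By the contour estimate of
\cite[Section 10]{d84}, we can fix $\vep$ so that, for every $k\in\N$, with
probability at least $1-4^{-k}$ one of $(0,0),(2,0),\dots,(2k-2,0)$ starts an
infinite oriented path of good sites. The same holds with the orientation
reversed.

Suppose that $(i,j)$ and $(i\pm1,j+1)$ are good. By planarity, one of the
horizontal crossings for $(i,j)$ leads from the vertical crossing for $(i,j)$ to
that for $(i\pm1,j+1)$, during $[(j+1)t,(j+2)t]$. A path of good sites therefore
produces an infection path. It follows that $e_{2kn}\le4^{-k}$, which gives the
bound on $m$. Also, with probability at least $1/2$, a doubly infinite path of
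good sites passes through $(0,0)$. On this event, a doubly infinite infection
path passes through $[0,n]\times\{t\}$. The past and the future of a given
space-time point are independent, so by time reversal the point lies on such a
path with probability $\theta^2$. A union bound completes the proof of
\eqref{eq:block}.

We need one more estimate. Let $\lambda>\lc$, and for $x\in\N$ let $\tau_x$ be
the first time at which $r_t=x$. Then $\tau_x/x\to1/\alpha$ a.s., by
\eqref{eq:speed}. Modify the process by infecting all sites to the left of the
edge whenever the edge reaches a new multiple of $x$. The modified edge reaches
$kx$ no later than $\tau_{kx}$, at a time that is a sum of $k$ independent
copies of $\tau_x$. The law of large numbers thus gives
$\mE\tau_x\le x/\alpha$. A path from $(-\infty,0]$ to $x$ contains a
left-right crossing of $[0,x]$, and so
\begin{align}\label{eq:H}
1-H_\lambda(x,t)\le\mP(\tau_x>t)\le\frac x{\alpha t}.
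\end{align}

Now fix $n\in\N$, set $t_n=10\,n^{11/6}/\vep$, and suppose that
$V_{\lc}(n,2t_n)>1-\vep$. The function $\lambda\mapsto H_\lambda(3n,t_n)$ is
continuous and increases from 0 to 1, so we can choose $\lambda$ with
\begin{align}\label{eq:choice}
H_\lambda(3n,t_n)=1-\vep.
\end{align}
If $\lambda\le\lc$, then \eqref{eq:cond} would hold at $\lc$, and
\eqref{eq:block} would contradict the fact that $\theta=0$ at $\lc$. Hence
$\lambda>\lc>1$, and \eqref{eq:cond} holds at $\lambda$ by monotonicity. By
\eqref{eq:main1} and \eqref{eq:block},
\begin{align}
\alpha^3\ge\frac{\theta m^2}2\ge\frac{(\log2)^2}{4n^{5/2}}\ge\frac1{27\,n^{5/2}}.
\end{align}
Then \eqref{eq:H} gives $1-H_\lambda(3n,t_n)\le9n^{11/6}/t_n<\vep$, contrary to
\eqref{eq:choice}.

We conclude that $V_{\lc}(n,2t_n)\le1-\vep$. Disjoint time intervals are
independent, so at $\lc$ we have
$\mP(\sigma_n>t)\le(1-\vep)^{\lfloor t/(2t_n)\rfloor}$. This implies
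\eqref{eq:main2} with $c=\vep^2/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Fix $t>0$ and $n\in\N$, and let $\delta=\mP(|r_t|\ge n)$. We will show that
\begin{align}\label{eq:confine}
\mP(\sigma_{18n}>t)\ge1-14\delta.
\end{align}
This suffices. Indeed, by \eqref{eq:main2}, the left-hand side is at most $1/2$
when $n=\lceil c't^{6/11}\rceil$, $c'$ is small and $t$ is large, and then
$\delta\ge1/28$.

We may assume that $\delta\le1/6$. Let $r_s^y=\max\xi_s^{(-\infty,y]}$, which has
the law of $y+r_s$. Call an infection path central if it goes from
$[-n,n]\times\{0\}$ to $(-2n,2n)\times\{t\}$. If $0<r_t^n<2n$ and $r_t^{-n}<0$,
then any path from $(-\infty,n]\times\{0\}$ to $(r_t^n,t)$ is central. Hence a
central path exists with probability at least $1-2\delta\ge2/3$.

Let $B=\{r_t^{-3n}>-2n\}$, so that $\mP(B)\le\delta$. By planarity, $B$ occurs
whenever $\pi(s)\le r_s^{-3n}$ for some central path $\pi$ and some $s\le t$.
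For fixed $s\le t$, reflection symmetry shows that a central path with
$\pi(s)\le0$ exists with probability at least $1/3$. This event and
$\{r_s^{-3n}\ge0\}$ are both increasing, and together they imply $B$. By the FKG
inequality,
\begin{align}\label{eq:fixed}
\mP(r_s\ge3n)\le3\delta\qquad(0\le s\le t).
\end{align}

Let $\tau$ be the first time at which $r^{-3n}$ equals $5n$. Suppose that
$\tau\le t$, that a central path exists, and that $B$ fails. Then that path is
to the right of $5n$ at time $\tau$, so $[5n,\infty)\times\{\tau\}$ is connected
to $(-\infty,2n]\times\{t\}$. By the strong Markov property, reflection and
\eqref{eq:fixed}, this has probability at most $3\delta$. Consequently,
\begin{align}
\mP\Big(\max_{s\le t}r_s\ge8n\Big)=\mP(\tau\le t)\le2\delta+\delta+3\delta=6\delta.
\end{align}
It follows that, with probability at least $1-2\delta-12\delta$, there is a
central path that stays in $(-9n,9n)$. This proves \eqref{eq:confine}.
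\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lmm:gap}]
We work with a planar discretization. For large $N,K\in\N$, take the vertex set
$\{-N,\dots,N\}\times\{0,\dots,K\}$ and two types of independent directed edges:
\begin{itemize}
\item
$(x,i)\to(x,i+1)$, open with probability $1-t/K$,
\item
$(x,i)\to(x+(-1)^i,i+1)$, open with probability $2\lambda t/K$.
\end{itemize}
We regard a path from $o=(0,0)$ to level $K$ as a function of the level, and
order such paths pointwise. Two paths cannot exchange their order without
sharing a vertex. Their pointwise maximum and minimum are therefore paths made
of edges of the original two.

Let $I=(-j,0)\times\{0\}$. Below, $J$ denotes a set of the form
$(0,k)\times\{0\}$, and $Y$ a set of the form $[-N,y]\times\{K\}$. Put
$Q(J,Y)=\{o\to Y\}\cap\{J\nto Y\}$. We claim that, if $J\supset J'$ and
$Y\subset Y'$, then
\begin{align}\label{eq:claim}
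\mP\big(I\nto Y\,\big|\,Q(J,Y)\big)\le\mP\big(I\nto Y'\,\big|\,Q(J',Y')\big),
\end{align}
provided that $Q(J,Y)$ has positive probability.

First we deduce the lemma from \eqref{eq:claim}. Take $J'=(0,k)\times\{0\}$ and
$J=(0,k')\times\{0\}$ with $k'\ge k$, let $Y'$ be the whole of level $K$, and
clear the denominators. Each of the four resulting probabilities is a difference
of two terms of the form $\mP(S\times\{0\}\nto Y)$ or
$\mP(S\times\{0\}\nto Y')$, with $S$ finite. Two consecutive levels perform one
step of length $2t/K$ of the contact process, up to an error $O(K^{-2})$ for
fixed $N$. So, as $K\uparrow\infty$ and then $N\uparrow\infty$, these terms
converge to their contact-process counterparts. We apply \eqref{eq:dual} and
then let $k'\uparrow\infty$ to get
\begin{align}
\mP\big(\xi_t^{(-\infty,y]}\cap(-j,\infty)=\{0\}\big)\,u_k(t)
 \le\mP\big(\xi_t^{(-\infty,y]}\cap[0,\infty)=\{0\}\big)\,g_{j,k}(t).
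\end{align}
By translation invariance, the first factor on the left sums over $y\in\Z$ to
$f_j(t)$, and the first factor on the right sums to 1. This gives
\eqref{eq:gap}.

To prove \eqref{eq:claim}, we introduce two Markov kernels on paths. For a
configuration $\omega$ and a path $\pi$, let $\omega^\pi$ be $\omega$ with the
edges of $\pi$ opened. Let $L(\omega,\pi)$ be the leftmost path that is open in
$\omega^\pi$. If $\pi$ ends in $Y$, let $R_Y(\omega,\pi)$ be the rightmost path
to $Y$ that is open in $\omega^\pi$, and let
$T_Y(\pi)=Y\cup\{(x,i):x\le\pi(i)\}$. Define
\begin{align}
\mathsf L(\pi,\cdot)&=\mP\big(L(\omega,\pi)\in\cdot\big),\\
\mathsf R_{J,Y}(\pi,\cdot)&=\mP\big(R_Y(\omega,\pi)\in\cdot\,\big|\,J\nto T_Y(\pi)\big).
\end{align}

Condition on $Q(J,Y)$, and let $\Pi$ and $\Gamma$ be the leftmost and rightmost
open paths from $o$ to $Y$. Write $\mu_{J,Y}$ for the law of $\Gamma$. The event
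$Q(J,Y)\cap\{\Gamma=\gamma\}$ depends only on the edges of $\gamma$ and the
edges to its right. Given this event, $\Pi$ therefore has the law
$\mathsf L(\gamma,\cdot)$, and $\{I\nto Y\}$ has probability
\begin{align}
\varphi(\gamma)=\mP\big(I\nto\{(x,i):x\ge\gamma(i)\text{ or }i=K\}\big).
\end{align}
The function $\varphi$ is increasing and does not depend on $J$ or $Y$. Thus
\eqref{eq:claim} will follow from the stochastic ordering
\begin{align}\label{eq:order}
\mu_{J,Y}\preceq\mu_{J',Y'}.
\end{align}

Similarly, the event that $\pi$ is the leftmost open path from $o$ to $Y$
depends only on the edges of $\pi$ and the edges to its left. On this event,
$Q(J,Y)$ coincides with $\{J\nto T_Y(\pi)\}$, which depends only on the edges to
the right of $\pi$. Given $\Pi=\pi$, the law of $\Gamma$ is therefore
$\mathsf R_{J,Y}(\pi,\cdot)$. Hence $\mu_{J,Y}$ is invariant for the kernel
$\mathsf L\mathsf R_{J,Y}$ on paths ending in $Y$. The kernel $\mathsf L$ sends
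every path to the minimal path $\pi_0$ with positive probability, so
$(\mathsf L\mathsf R_{J,Y})^n(\pi_0,\cdot)\to\mu_{J,Y}$ as $n\uparrow\infty$.
The same holds for $J',Y'$. By induction on $n$, \eqref{eq:order} is now reduced
to the following statement: if $\pi\le\pi'$, with $\pi$ ending in $Y$ and $\pi'$
in $Y'$, then
\begin{align}\label{eq:mono}
\mathsf L(\pi,\cdot)\preceq\mathsf L(\pi',\cdot),&&
\mathsf R_{J,Y}(\pi,\cdot)\preceq\mathsf R_{J',Y'}(\pi',\cdot).
\end{align}

Consider the path $R_Y(\omega,\pi)\vee\pi'$, which ends in $Y'$. Any of its
edges that is not in $\pi'$ is an edge of $R_Y(\omega,\pi)$ with an endpoint
strictly to the right of $\pi'$. Such an edge is not in $\pi$, so it is open in
$\omega$. Consequently,
\begin{align}\label{eq:pointwise}
R_Y(\omega,\pi)\le R_{Y'}(\omega,\pi').
\end{align}
The mirror argument gives $L(\omega,\pi)\le L(\omega,\pi')$, and hence the first
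relation in \eqref{eq:mono}.

For the second relation, write $T=T_Y(\pi)$ and $T'=T_{Y'}(\pi')$, so that
$T\subset T'$. Let $\psi$ be an increasing function of paths, and let
$\Psi=\psi(R_Y(\omega,\pi))$. The path $R_Y(\omega,\pi)$ is the rightmost path
to $Y$ made of edges of $\pi$ and of $C^-(T)$. So $\Psi$ is an increasing
function of $C^-(T)$. The indicator of $\{J\nto T\}$ is a decreasing function of
$C^-(T)$, and that of $\{J'\nto T'\}$ is a decreasing function of $C^+(J')$.
Both events are contained in $\{J'\nto T\}$. Two applications of
Theorem~\ref{thm:bhk} with $S=J'$ give
\begin{align}
\mE[\Psi\,|\,J\nto T]\le\mE[\Psi\,|\,J'\nto T]\le\mE[\Psi\,|\,J'\nto T'].
\end{align}
(If $J'$ is empty, the FKG inequality suffices.) Together with
\eqref{eq:pointwise}, this proves \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:four}]
For $a,b>0$ and $x\ge0$, let $A(x;a,b)$ be the area of
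$\{(s,s')\in[0,a]\times[0,b]:s+s'\le x\}$. It is nondecreasing in each variable.
With $q(w)=\frac12\max\{w,0\}^2$, inclusion-exclusion gives
\begin{align}\label{eq:A}
A(x;a,b)=q(x)-q(x-a)-q(x-b)+q(x-a-b).
\end{align}
We take
\begin{align}
\Omega(x)=\mE A(x;X,X').
\end{align}
For $x,a,b\ge1$ we have $\frac12\le A(x;a,b)\le ab$, so $\Omega$ has the
required range.

Let $\Delta(x,x';a,b)=A(x+x';a,b)-A(x;a,b)-A(x';a,b)$. We need three facts:
\begin{gather}
\Delta(x,x';a,b)=-\Delta(a,b;x,x'),\label{eq:anti}\\
\Delta(x,x';a,b)\le x\min\{x',a,b\},\label{eq:upper}\\
A(x';x,a)\ge\tfrac12x\min\{x',a\}\qquad\text{if }x\le x'.\label{eq:lower}
\end{gather}
By \eqref{eq:A}, $\Delta(x,x';a,b)$ is the mixed fourth difference of $q$ at 0,
with increments $x,x',-a,-b$. Exchanging the two pairs replaces $q(w)$ by
$q(-w)$. Since $q(w)+q(-w)=w^2/2$ has vanishing fourth differences,
\eqref{eq:anti} follows. Next,
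\begin{align}
\Delta(x,x';a,b)=\int_0^x\!\int_0^{x'}A''(s+s';a,b)\,ds'\,ds,
\end{align}
where $A''(w;a,b)$ equals 1 for $0<w<\min\{a,b\}$ and is nonpositive for larger
$w$. This gives \eqref{eq:upper}. Finally, the region defining $A(x';x,a)$
contains the triangle with vertices $(0,0)$, $(x,0)$ and $(0,\min\{x',a\})$,
which gives \eqref{eq:lower}.

Given $x_1,\dots,x_4>0$, write $A_{ij}(\cdot)=A(\cdot\,;x_k,x_l)$, where
$\{i,j,k,l\}=\{1,2,3,4\}$. We claim that, for all $h_1,\dots,h_4\ge0$,
\begin{align}\label{eq:det}
\sum_{i<j}A_{ij}(x_i+x_j)\max\{h_i,h_j\}\ge\sum_i\sum_{j\ne i}A_{ij}(x_i)\,h_i.
\end{align}
Substitute four independent copies of $X$ for the $x_i$, put $h_i=h(x_i)$, and
take expectations. There are 6 terms on the left and 12 on the right, so
\eqref{eq:det} implies \eqref{eq:four}.

Since $h_i=\int_0^\infty\mathbf 1\{h_i>v\}\,dv$, and likewise for the maxima, it
is enough to prove \eqref{eq:det} when $h$ is the indicator of a set
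$U\subset\{1,2,3,4\}$.
\begin{itemize}
\item
If $|U|\le1$, then \eqref{eq:det} holds because $A_{ij}$ is nondecreasing.
\item
If $|U|=4$, the two sides differ by $\sum_{i<j}\Delta(x_i,x_j;x_k,x_l)$. This
sum is zero, since complementary pairs cancel by \eqref{eq:anti}.
\item
If $|U|=3$, the left-hand side is the same as for $|U|=4$, and the right-hand
side is smaller.
\item
If $|U|=2$, we may assume that $U=\{3,4\}$ and $x_1\le x_2$. Subtracting the
identity for $|U|=4$, we see that the left-hand side minus the right-hand side
equals
\begin{align}
\sum_{i\in\{1,2\}}\sum_{j\in\{3,4\}}A_{ij}(x_i)-\Delta(x_1,x_2;x_3,x_4).
\end{align}
By \eqref{eq:lower}, each of $A_{23}(x_2)$ and $A_{24}(x_2)$ is at least
$\frac12x_1\min\{x_2,x_3,x_4\}$. By \eqref{eq:upper}, the difference is
therefore nonnegative.
\end{itemize}
This proves \eqref{eq:det}, and with it the lemma.
\end{proof}

\begin{thebibliography}{99}
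\bibitem{ag16}E.D. Andjel and L.F. Gray.
Extreme paths in oriented two-dimensional percolation.
\emph{J. Appl. Probab.}~\textbf{53} (2016): 369--380.

\bibitem{bhk1}J. van den Berg, O. H\"aggstr\"om and J. Kahn.
Some conditional correlation inequalities for percolation and related processes.
\emph{Random Structures Algorithms}~\textbf{29} (2006): 417--435.

\bibitem{bhk2}J. van den Berg, O. H\"aggstr\"om and J. Kahn.
Proof of a conjecture of N. Konno for the 1D contact process.
\emph{IMS Lecture Notes Monogr. Ser.}~\textbf{48} (2006): 16--23.
\texttt{arXiv:math/0608216}.

\bibitem{bg90}C. Bezuidenhout and G. Grimmett.
The critical contact process dies out.
\emph{Ann. Probab.}~\textbf{18} (1990): 1462--1482.

\bibitem{dctt18}H. Duminil-Copin, V. Tassion and A. Teixeira.
The box-crossing property for critical two-dimensional oriented percolation.
\emph{Probab. Theory Related Fields}~\textbf{171} (2018): 685--708.

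\bibitem{d80}R. Durrett.
On the growth of one dimensional contact processes.
\emph{Ann. Probab.}~\textbf{8} (1980): 890--907.

\bibitem{d84}R. Durrett.
Oriented percolation in two dimensions.
\emph{Ann. Probab.}~\textbf{12} (1984): 999--1040.

\bibitem{dg83}R. Durrett and D. Griffeath.
Supercritical contact processes on $\Z$.
\emph{Ann. Probab.}~\textbf{11} (1983): 1--15.

\bibitem{dl88}R. Durrett and X.-F. Liu.
The contact process on a finite set.
\emph{Ann. Probab.}~\textbf{16} (1988): 1158--1173.

\bibitem{ds88}R. Durrett and R.H. Schonmann.
The contact process on a finite set.~II.
\emph{Ann. Probab.}~\textbf{16} (1988): 1570--1583.

\bibitem{dst89}R. Durrett, R.H. Schonmann and N.I. Tanaka.
The contact process on a finite set.~III: The critical case.
\emph{Ann. Probab.}~\textbf{17} (1989): 1303--1321.

\bibitem{h74}T.E. Harris.
Contact interactions on a lattice.
\emph{Ann. Probab.}~\textbf{2} (1974): 969--988.

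\bibitem{hl78}R. Holley and T.M. Liggett.
The survival of contact processes.
\emph{Ann. Probab.}~\textbf{6} (1978): 198--206.

\bibitem{j99}I. Jensen.
Low-density series expansions for directed percolation: I. A new efficient
algorithm with applications to the square lattice.
\emph{J. Phys. A}~\textbf{32} (1999): 5233--5249.

\bibitem{l85}T.M. Liggett.
\emph{Interacting Particle Systems} (Springer, 1985).

\bibitem{lss97}T.M. Liggett, R.H. Schonmann and A.M. Stacey.
Domination by product measures.
\emph{Ann. Probab.}~\textbf{25} (1997): 71--95.

\bibitem{s02}A. Sakai.
Hyperscaling inequalities for the contact process and oriented percolation.
\emph{J. Stat. Phys.}~\textbf{106} (2002): 201--211.

\bibitem{s18}A. Sakai.
Hyperscaling for oriented percolation in $1+1$ space-time dimensions.
\emph{J. Stat. Phys.}~\textbf{171} (2018): 462--469.

\bibitem{sp26}M. Spece.
On the equivalence of uniform curvature and usefulness in planar first-passage
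percolation. Preprint (2026). \texttt{arXiv:2612.47192}.
\end{thebibliography}
\end{document}
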